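\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Spanning trees of optimal stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected weighted graph on $n$ vertices has a random spanning tree that stretches each distance by a factor of $O(\log n)$ in expectation. This confirms a conjecture of Alon, Karp, Peleg and West. We also show that the sharp nonlinear Dvoretzky theorem can be realized inside the graph: for every $\e\in(0,1)$ there are a spanning tree and a set of at least $n^{1-\e}$ vertices whose distances to all other vertices are stretched by a factor of $O(1/\e)$. Both bounds are optimal. They are special cases of estimates in which $1/n$ is replaced by the mass of a ball with respect to an arbitrary probability measure.
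\end{abstract}

\maketitle

\section{Introduction}

We prove the following two theorems. In both, $C\in(0,\infty)$ is a universal constant.

\begin{theorem}\label{thm:stretch}
Let $G=(V,E)$ be a finite connected weighted graph and let $\mu$ be a probability measure on $V$. There is a random spanning tree $T$ of $G$ such that for all $x\in V$ and $r\in(0,\infty)$,
\begin{equation}\label{eq:stretch}
\E\Big[\max_{y\in B(x,r)}d_T(x,y)\Big]\le Cr\log\left(\frac{e}{\mu(B(x,r))}\right).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ramsey}
Let $G$ and $\mu$ be as above, and let $\e\in(0,1)$. There is a random spanning tree $T$ of $G$ such that for all $x\in V$ and $r\in[0,\infty)$,
\begin{equation}\label{eq:ramsey}
\P\left[\forall\, y\in V,\quad d_T(x,y)\le \frac{C}{\e}\max\{r,d(x,y)\}\right]\ge \mu(B(x,r))^{\e}.
\end{equation}
\end{theorem}

Here a weighted graph has edge lengths $\ell:E\to(0,\infty)$, its shortest path metric is $d$, and $B(x,r)=\{y\in V:\ d(x,y)\le r\}$. A spanning tree $T$ inherits its edge lengths from $G$, so its shortest path metric satisfies $d_T\ge d$.

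The ultrametric skeleton theorem of Mendel and Naor~\cite{MN13}, and the results that led to it, approximate a metric space by an abstract tree. The vertices and edges of that tree need not belong to the space. When the space is a graph, one would like the tree to be a subgraph. The best earlier constructions known to us pay a factor of $\log\log n$ for this requirement. Theorems~\ref{thm:stretch} and~\ref{thm:ramsey} show that it costs only a constant factor in the two basic approximation problems, which we now describe.

\subsection{Low stretch spanning trees}
Take $\mu$ to be uniform and $r=d(x,y)$ in Theorem~\ref{thm:stretch}.

\begin{corollary}\label{cor:akpw}
Every connected weighted graph on $n$ vertices has a random spanning tree $T$ with
$$
\E\,[d_T(x,y)]\le C\log(en)\,d(x,y)\qquad\text{for all } x,y\in V.
$$
In particular, for every probability measure on the edges there is a spanning tree for which the average of the stretch $d_T(x,y)/\ell(xy)$ over $xy\in E$ is at most $C\log(en)$.
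\end{corollary}

Alon, Karp, Peleg and West~\cite{AKPW95} introduced this problem. They proved an upper bound of $\exp(O(\sqrt{\log n\log\log n}))$ and a lower bound of order $\log n$, and conjectured that the lower bound is the truth. The upper bound was improved to $O(\log^2n\log\log n)$ by Elkin, Emek, Spielman and Teng~\cite{EEST08}, to $O(\log n\log\log n\,(\log\log\log n)^3)$ by Abraham, Bartal and Neiman~\cite{ABN08}, and to $O(\log n\log\log n)$ by Abraham and Neiman~\cite{AN19}. For trees that are not required to be subgraphs, the bound $O(\log n)$ is due to Fakcharoenphol, Rao and Talwar~\cite{FRT04}, following Bartal~\cite{Bar96}. Corollary~\ref{cor:akpw} proves the conjecture.

Other choices of $\mu$ give finer information. For example, if $V=\{v_1,\ldots,v_n\}$ and $\mu(\{v_j\})$ is proportional to $j^{-2}$, then every distance from $v_j$ has expected stretch $O(\log(j+1))$, independently of $n$.

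\subsection{Nonlinear Dvoretzky theorems inside a graph}
Bourgain, Figiel and Milman~\cite{BFM86} asked how large a subset of an arbitrary $n$-point metric space can be embedded into Hilbert space with a given distortion. After the work of Bartal, Linial, Mendel and Naor~\cite{BLMN05}, the sharp answer for large distortion was found in~\cite{MN07}: some subset of size $n^{1-\e}$ embeds with distortion $O(1/\e)$, even into an ultrametric space. The skeleton theorem~\cite{MN13} strengthens this as follows (see~\cite{Men26} for a short proof). For every probability measure $\mu$ there are a subset $S$ of ultrametric distortion $O(1/\e)$ and a probability measure $\nu$ on $S$ such that
\begin{equation}\label{eq:skeleton}
\nu(B(x,r))\le\mu(B(x,C_\e r))^{1-\e}\qquad\text{for all $x$ and $r\ge0$}.
\end{equation}
The case $r=0$ gives $\sum_{x\in S}\mu(\{x\})^{1-\e}\ge1$. We obtain this conclusion with a spanning tree in the role of the ultrametric.

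\begin{corollary}\label{cor:dvo}
For $G,\mu,\e$ as in Theorem~\ref{thm:ramsey} there are a spanning tree $T$ and a set $S\subseteq V$ such that $\sum_{x\in S}\mu(\{x\})^{1-\e}\ge1$ and
$$
d(x,y)\le d_T(x,y)\le\frac{C}{\e}\,d(x,y)\qquad\text{for all $x\in S$ and $y\in V$}.
$$
In particular, one can find such a set $S$ with $|S|\ge|M|^{1-\e}$ inside any given $M\subseteq V$.
\end{corollary}

Indeed, let $S$ consist of the points $x$ in the support of $\mu$ for which the event in~\eqref{eq:ramsey} holds with $r=0$. The expectation of $\sum_{x\in S}\mu(\{x\})^{1-\e}$ is at least $1$. For the last assertion take $\mu$ uniform on $M$.

Abraham, Chechik, Elkin, Filtser and Neiman~\cite{ACEFN20} proved the last assertion with distortion $O(\e^{-1}\log\log n)$. As in their work, the statement can be iterated. For an integer $k\ge2$, deleting $|M|^{1-1/k}$ points from $M$ decreases $|M|^{1/k}$ by at least $1/k$. Hence there are at most $kn^{1/k}$ spanning trees such that every vertex has one tree that preserves all of its distances up to a factor of $O(k)$.

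\begin{remark}
Both corollaries are sharp up to the value of $C$. By~\cite{ES63}, for all integers $k\ge4$ and $D\ge2$ there is a connected $k$-regular graph of girth at least $D+2$ on $n\le k^{O(D)}$ vertices. Give its edges unit length. An edge outside a spanning tree then has stretch greater than $D$. For $k=4$ at least half of the edges are outside the tree, so the average stretch is at least a constant multiple of $\log n$. If all the edges that meet $S$ have stretch at most $D$, then they all lie in the tree. Therefore $|S|\le 2n/k\le n^{1-c/D}$ for a universal constant $c>0$.
\end{remark}

\begin{remark}
We do not prove that the set $S$ of Corollary~\ref{cor:dvo} can be chosen to carry a measure satisfying~\eqref{eq:skeleton} at all radii. The proof of Theorem~\ref{thm:stretch} gives a polynomial time sampling procedure, but we do not address the nearly linear running time that is achieved in~\cite{AN19}.
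\end{remark}

\subsection{The method}
We build the tree by repeatedly cutting off \emph{petals}. These are the clusters of Abraham and Neiman~\cite{AN19}, who developed them from the cones of~\cite{EEST08}. A petal contains a shortest path that is put into the tree and is counted at half of its length, and this discount pays for the detours that cutting creates. Truncated exponential radii, centers of small local volume growth, and the telescoping of growth rates over scales are also established tools; see~\cite{Bar96,Bar04,FRT04,MN07,ABN11}.

The obstacle to combining these tools is that a petal extends toward the root. There it may cut through regions whose volume growth is much smaller than that of its center, and these regions cannot pay for the cut. We overcome this with two changes.

First, the distinguished path of a cluster is never cut, and a cluster has no single scale. Instead every vertex $v$ has a \emph{height} $H(v)$, which is comparable to its distance from that path. We show that the cost of separating $v$ from a nearby vertex is $O(H(v))$. We also show that a petal aimed at a vertex $t$ contains no vertex of height less than $H(t)/2$, and lowers the height of each of its vertices by at least $H(t)/6$.

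Second, the next petal is aimed at a vertex that maximizes $H^3/\lambda$, where $\lambda$ is the logarithmic volume growth at the vertex's own height. Then the vertices that the petal can reach have growth at least a constant multiple of $\lambda(t)$. Those that lie far above $t$ are cut at a scale much too fine for them, but their growth is so large that they can pay for it.

Section~\ref{sec:petals} is deterministic. Theorems~\ref{thm:stretch} and~\ref{thm:ramsey} are proved in Sections~\ref{sec:stretch} and~\ref{sec:ramsey}. The proofs use no external results.

\section{Petals and heights}\label{sec:petals}

For $Y\subseteq V$ let $d_Y$ be the shortest path metric of the subgraph induced on $Y$, and let $B_Y(x,r)$ be the corresponding closed ball. If $Y\subseteq X$ then $d_Y\ge d_X$ on $Y$. If $B(x,\rho)\subseteq Y$ then $d_Y(x,y)=d(x,y)$ for all $y\in B(x,\rho)$, because a shortest path from $x$ to $y$ stays in $B(x,\rho)$.

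A \emph{block} is a pair $(X,P)$, where $X\subseteq V$ induces a connected subgraph and $P$ is a shortest path in this subgraph. The path may be a single vertex, and one of its endpoints $o$ is designated as the \emph{root}. For $x\in X$ define
\begin{equation}\label{eq:defH}
F(x)=\min_{p\in P}\big(d_X(o,p)+2d_X(p,x)\big)\qquad\text{and}\qquad H(x)=F(x)-d_X(o,x).
\end{equation}
We call $H(x)$ the \emph{height} of $x$. With respect to $d_X$, the function $F$ is $2$-Lipschitz and $H$ is $3$-Lipschitz. The triangle inequality gives
\begin{equation}\label{eq:Hdist}
H(x)\ge d_X(x,P).
\end{equation}
On $P$ we have $F=d_X(o,\cdot)$ and $H=0$. The functions $F$ and $H$ stay fixed while vertices are removed from the block.

Call a set $Y$ with $P\subseteq Y\subseteq X$ \emph{admissible} if every $x\in Y\setminus P$ has a neighbor $x'\in Y$ with
\begin{equation}\label{eq:descend}
F(x)=F(x')+2\ell(xx').
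\end{equation}
The set $X$ is admissible: let $x'$ be the next vertex on a shortest path from $x$ to a minimizer in~\eqref{eq:defH}.

Let $Y$ be admissible and fix a \emph{target} $t\in Y\setminus P$. Iterating~\eqref{eq:descend} gives a path $Q\subseteq Y$ from $t$ to $P$ along which $F$ decreases at rate exactly $2$. Since $F$ is $2$-Lipschitz, $Q$ is a shortest path both for $d_X$ and for $d_Y$. In particular, $Y$ induces a connected subgraph. For $p\in Q$ and $x\in Y$ put
\begin{equation}\label{eq:deff}
\sigma(p,x)=F(p)+2d_Y(p,x)-F(x)\ge0,\qquad f(x)=\min_{p\in Q}\Big(\tfrac12d_Y(t,p)+\sigma(p,x)\Big).
\end{equation}
The function $f$ is $4$-Lipschitz with respect to $d_Y$, and $f(t)=0$. For $0<\tau\le H(t)/12$, the \emph{petal} with target $t$ and parameter $\tau$ is
$$
A=\{x\in Y:\ f(x)\le\tau\}.
$$

\begin{lemma}\label{lem:petal}
The petal $A$ has the following properties.
\begin{enumerate}
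\item If $x\in A$ then $H(x)\ge H(t)/2$ and $d_X(t,x)\le H(x)$. In particular, $A\cap P=\emptyset$.
\item The set $Y\setminus A$ is admissible.
\item The set $P'=Q\cap A$ is an initial segment of $Q$, from $t$ to some vertex $z$. It is followed on $Q$ by a vertex $u\in Y\setminus A$. The pair $(A,P')$, with root $z$, is a block.
\item Let $F',H'$ be the functions~\eqref{eq:defH} of the block $(A,P')$. For every $x\in A$,
\begin{align}
H'(x)&\le H(x)-\tfrac16H(t),\label{eq:progress}\\
\ell(uz)+F'(x)&\le\min\big\{F(x)-F(u),\ 2H(x)-2H(u)\big\}.\label{eq:noloss}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in A$ and a vertex $p\in Q$ that attains the minimum in~\eqref{eq:deff}. Write $b=d_Y(p,x)$ and $\sigma=\sigma(p,x)$, so that
\begin{equation}\label{eq:witness}
\tfrac12d_Y(t,p)+\sigma\le\tau.
\end{equation}
We have $F(x)=F(p)+2b-\sigma$ and $d_X(o,x)\le d_X(o,p)+b$. As $H$ is $3$-Lipschitz, it follows that
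\begin{equation}\label{eq:Hlower}
H(x)\ge H(p)+b-\sigma\ge H(t)-3d_Y(t,p)-\sigma+b\ge H(t)-6\tau+b\ge\tfrac12H(t)+b.
\end{equation}
Also $d_X(t,x)\le2\tau+b\le H(x)$. This proves (1).

Suppose that $v\in Y\setminus(A\cup P)$ and that $v'\in Y$ is a neighbor with $F(v)=F(v')+2\ell(vv')$. Then $\sigma(q,v)\le\sigma(q,v')$ for every $q\in Q$. Hence $f(v')\ge f(v)>\tau$, which proves (2).

If $q,q'\in Q$ and $q'$ is closer to $t$ than $q$ is, then $\sigma(q',q)=4d_Y(q',q)$. It follows that $f(q)=\frac12d_Y(t,q)$ for all $q\in Q$. Thus $Q\cap A$ is an initial segment of $Q$. It omits the last vertex of $Q$ by (1), so $u$ exists, and
\begin{equation}\label{eq:tip}
d_Y(t,z)\le2\tau<d_Y(t,u).
\end{equation}
By~\eqref{eq:witness} we have $p\in P'$. If $v$ lies on a $d_Y$-shortest path from $p$ to $x$, then $F(x)\le F(v)+2d_Y(v,x)$ gives $\sigma(p,v)\le\sigma$, so $v\in A$. Therefore $A$ induces a connected subgraph and $d_A(p,x)=b$. The path $P'$ is a shortest path in $Y$, hence also in $A$. This proves (3).

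We now have $F'(x)\le d_Y(z,p)+2b$ and $d_A(z,x)\ge b-d_Y(z,p)$. By~\eqref{eq:Hlower} and~\eqref{eq:tip},
$$
H'(x)\le b+2d_Y(z,p)\le H(x)-\tfrac12H(t)+4\tau\le H(x)-\tfrac16H(t).
$$
Finally, put $a=d_Y(u,p)=\ell(uz)+d_Y(z,p)$, so that $\ell(uz)+F'(x)\le a+2b$. By~\eqref{eq:witness} and~\eqref{eq:tip} we have $\sigma\le a/2$. Since $F(p)=F(u)+2a$,
$$
F(x)-F(u)=2a+2b-\sigma\ge\tfrac32a+2b.
$$
Since $d_X(o,x)-d_X(o,u)\le a+b$, this gives $H(x)-H(u)\ge\frac12a+b$. Both bounds in~\eqref{eq:noloss} follow.
\end{proof}

We construct a tree on a block $(X,P)$ recursively. Start with $Y=X$. As long as $Y\ne P$, perform a \emph{step}: choose a target and a parameter, and remove the resulting petal from $Y$. Each petal is a block with fewer vertices than $X$, so we can construct a tree on it. The tree on $(X,P)$ is the union of $P$, the trees on the petals, and the edges $uz$ of Lemma~\ref{lem:petal}, one for each petal.

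\begin{lemma}\label{lem:tree}
For any choice of targets and parameters, the result is a spanning tree $T$ of the subgraph induced on $X$. For all $x,y\in X$ it satisfies $d_T(o,x)\le F(x)$, $d_T(x,P)\le2H(x)$, and
\begin{equation}\label{eq:treebound}
d_T(x,y)\le8H(x)+13d_X(x,y).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|X|$. Start from $P$, where the first two inequalities are clear, and add the petals in the reverse of the order in which they were removed. Each petal is attached by the single edge $uz$ to a vertex $u$ that is already present, so we obtain a tree. If $x$ is in this petal, the inductive hypothesis gives $d_T(u,x)\le\ell(uz)+F'(x)$. By~\eqref{eq:noloss}, the first two inequalities pass from $u$ to $x$.

Let $q,q'\in P$ be the vertices of $P$ nearest in $T$ to $x$ and $y$, respectively. As $P$ is a shortest path,
$$
d_T(q,q')=d_X(q,q')\le2H(x)+d_X(x,y)+2H(y).
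$$
Hence $d_T(x,y)\le4H(x)+4H(y)+d_X(x,y)$. Now use $H(y)\le H(x)+3d_X(x,y)$.
\end{proof}

From now on $T$ is the tree constructed on $(V,\{o\})$, for an arbitrary $o\in V$. The tree on every block of the recursion is a subtree of $T$, so~\eqref{eq:treebound} holds for $T$ in each of these blocks.

For $x\in V$ let $X_0=V\supseteq X_1\supseteq\cdots$ be the successive blocks that contain $x$, and let $H_i$ be the height of $x$ in $X_i$. By~\eqref{eq:progress} the sequence $(H_i)$ is strictly decreasing, and its last term is $0$.

\section{Proof of Theorem~\ref{thm:stretch}}\label{sec:stretch}

In proving either theorem we may assume that $\mu$ has full support. Indeed, $G$ has finitely many spanning trees, so we can approximate $\mu$ by measures of full support and pass to a limit of the laws of the corresponding trees. We write $\lesssim$ for an inequality that holds up to a universal constant factor, and we fix $K=1000$.

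Consider a block $(X,P)$ at a moment when the remaining set is $Y$. For $v\in Y\setminus P$ define
\begin{equation}\label{eq:growth}
g(v)=\log\frac{\mu\big(B_X(v,KH(v))\big)}{\mu\big(B_Y(v,H(v)/K)\big)}\ge0,\qquad\lambda(v)=1+g(v),\qquad s(v)=\frac{H(v)^3}{\lambda(v)}.
\end{equation}
We call $s(v)$ the \emph{score} of $v$. The numerator in $g(v)$ refers to $X$ and the denominator to $Y$. Thus $g(v)$ can only increase as petals are removed from the block.

In this section and the next, the parameter of a step with target $t$ is chosen at random, with fresh randomness at each step. Put $\beta=4\lambda(t)$, let $U\in[0,1]$ have density proportional to $\xi\mapsto e^{-\beta\xi}$, and set
$$
\tau=\frac{H(t)}{24}(1+U).
$$
Since $f$ is $4$-Lipschitz and $f(t)=0$, the petal always contains $B_Y(t,H(t)/96)$.

Let $B=B(x,\rho)$ be a ball that is contained in $Y$ at the start of a step, where $x\notin P$ and $\rho\le H(x)/K$. The step \emph{hits} $B$ if the petal meets $B$, and otherwise it \emph{misses} $B$. A step that hits $B$ \emph{swallows} it if the petal contains $B$, and otherwise it \emph{splits} it. The step is \emph{critical} if, given the past, it splits $B$ with positive probability.

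If the step hits $B$ or is critical, then some $y\in B$ lies in the petal with parameter $H(t)/12$. Since $H(y)\le(1+3/K)H(x)$, Lemma~\ref{lem:petal}(1) gives
\begin{equation}\label{eq:near}
H(t)\le3H(x)\qquad\text{and}\qquad d_X(t,x)\le2H(x).
\end{equation}

Put $w=192\rho/H(t)$. The oscillation of $f$ on $B$ is at most $8\rho$. So there are $0\le\alpha_1\le\alpha_2\le1$ with $\alpha_2-\alpha_1\le w$ such that, almost surely, $B$ is hit exactly when $U\ge\alpha_1$ and swallowed exactly when $U\ge\alpha_2$. Conditionally on the past, we therefore have
\begin{equation}\label{eq:split}
\P[\text{split}]=\frac{e^{-\beta\alpha_1}-e^{-\beta\alpha_2}}{1-e^{-\beta}}\le\big(1-e^{-\beta w}\big)\frac{e^{-\beta\alpha_1}}{1-e^{-\beta}}\le\big(1-e^{-\beta w}\big)\big(\P[\text{hit}]+2e^{-\beta}\big).
\end{equation}
Define the \emph{charge} of the step to be $\gamma=0$ if the step is not critical, and otherwise
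\begin{equation}\label{eq:charge}
\gamma=\lambda(t)\frac{H(x)}{H(t)}\Big(\1_{\text{hit}}+e^{-2\lambda(t)}\Big).
\end{equation}
The next lemma bounds the total charge for each individual outcome of the construction.

\begin{lemma}\label{lem:charge}
Fix $x\in V$, $r\ge0$ and an integer $m\ge0$. For $0\le i<m$, suppose that $H_i>0$ and that $B_i=B(x,\rho_i)\subseteq X_i$, where $r\le\rho_i\le H_i/K$. In the block $X_i$ consider the steps up to and including the first one that hits $B_i$. Assume that
\begin{itemize}
\item each of these steps that hits $B_i$ or is critical has $s(t)\ge s(x)$;
\item if $i<m-1$, then the step that hits $B_i$ swallows it.
\end{itemize}
Let $t_i$ be the target of the step that hits $B_i$, let $g_i$ be the value of $g(x)$ at the start of that step, and put $\theta_i=H(t_i)/H_i$. Then
\begin{enumerate}
\item[(a)] $(1+g_i)^{-1/3}\le\theta_i\le3$;
\item[(b)] the total charge of the steps considered in $X_i$ is $\lesssim g_i\theta_i$;
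\item[(c)] $\sum_{i<m}g_i\theta_i\lesssim\log\big(1/\mu(B(x,r))\big)$.
\end{enumerate}
\end{lemma}

We first deduce Theorem~\ref{thm:stretch}, and prove the lemma afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
At every step, let the target be a vertex of $Y\setminus P$ with maximal score.

Fix $x\in V$ and $r>0$, and write $B=B(x,r)$. The indices $i$ with $B\subseteq X_i$ and $H_i\ge Kr$ form an initial segment $\{0,\ldots,m-1\}$, possibly empty. In each of these blocks, observe the steps up to and including the first one that hits $B$. This is a sequence of steps of bounded length, and whether it continues is determined by the past.

If an observed step in $X_i$ splits $B$, then~\eqref{eq:treebound} gives $\max_{y\in B}d_T(x,y)\le8H_i+13r\le9H_i$. If no observed step splits $B$, then $B\subseteq X_m$ and $H_m<Kr$, so the maximum is at most $(8K+13)r$. Hence
\begin{equation}\label{eq:decomp}
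\max_{y\in B}d_T(x,y)\le(8K+13)r+9\sum_{\text{observed steps}}H(x)\1_{\text{split}},
\end{equation}
where $H(x)$ is the height of $x$ in the block in which the step occurs.

We have $1-e^{-\beta w}\le\beta w=768r\lambda(t)/H(t)$ and $2e^{-\beta}\le e^{-2\lambda(t)}$. By~\eqref{eq:split} and~\eqref{eq:charge}, each observed step satisfies, conditionally on the past,
$$
\E\big[H(x)\1_{\text{split}}\big]\le768r\,\E[\gamma].
$$
Lemma~\ref{lem:charge} applies with $\rho_i=r$. It shows that the total charge of the observed steps is always $\lesssim\log(1/\mu(B))$. Taking expectations in~\eqref{eq:decomp} gives~\eqref{eq:stretch}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:charge}]
Work first in a single block $(X,P)=(X_i,P_i)$, where $H(x)=H_i$. At each considered step that hits $B_i$ or is critical, the assumption $s(t)\ge s(x)$ and the monotonicity of $g(x)$ give
\begin{equation}\label{eq:score}
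1\le\lambda(t)\le\lambda(x)\left(\frac{H(t)}{H_i}\right)^3\le(1+g_i)\left(\frac{H(t)}{H_i}\right)^3.
\end{equation}
Together with~\eqref{eq:near}, this proves (a).

To prove (b) we may assume that some considered step is critical. We claim that then
\begin{equation}\label{eq:nondom}
g_i\ge\log\big(1+e^{-53}\big).
\end{equation}
It suffices to prove this lower bound for $g(x)$ at a critical step, and we may assume that $g(x)\le1$ there. By~\eqref{eq:near} and~\eqref{eq:score} we then have $H_i\le2H(t)$ and $\lambda(t)\le54$. As the step is critical, some $y\in B_i$ satisfies $f(y)>H(t)/24$, and hence $d_Y(t,y)>H(t)/96$. Therefore
$$
d_Y(t,x)>\frac{H(t)}{96}-\frac{H_i}{K}\ge\frac{H(t)}{K}+\frac{H_i}{K}.
$$
So the balls $D=B_Y(t,H(t)/K)$ and $D'=B_Y(x,H_i/K)$ are disjoint. We also have $d_X(t,x)\le2H_i$ and $H_i/2\le H(t)\le3H_i$. Thus $D\cup D'$ is contained both in $B_X(t,KH(t))$ and in $B_X(x,KH_i)$. The first inclusion gives $\mu(D)\ge e^{-g(t)}\mu(D')\ge e^{-53}\mu(D')$. The second then gives $e^{g(x)}\ge1+e^{-53}$, proving~\eqref{eq:nondom}.

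In view of~\eqref{eq:nondom}, it remains to show that the total charge is $\lesssim(1+g_i)\theta_i$. The term $\1_{\text{hit}}$ in~\eqref{eq:charge} is nonzero only at the last considered step. By~\eqref{eq:score} it contributes at most
$$
\lambda(t_i)/\theta_i\le(1+g_i)\theta_i^2\le3(1+g_i)\theta_i.
$$
Let $\mathcal T$ be the set of targets of the critical steps. For $t\in\mathcal T$, evaluate $g(t)$ and $D_t=B_Y(t,H(t)/K)$ at the step whose target is $t$. The sets $D_t$ lie in different petals, so they are disjoint. Since $\lambda(t)e^{-2\lambda(t)}\le e^{-g(t)}$, the rest of the charge is at most
\begin{equation}\label{eq:error}
\sum_{t\in\mathcal T}\frac{H_i}{H(t)}e^{-g(t)}.
\end{equation}

Let $W$ be an integer power of $2$, and consider the targets $t\in\mathcal T$ with $W\le H(t)<2W$. If there are any, then~\eqref{eq:near} and~\eqref{eq:score} give
\begin{equation}\label{eq:range}
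\tfrac12(1+g_i)^{-1/3}H_i\le W\le3H_i.
\end{equation}
For each of them use~\eqref{eq:Hdist} to choose $q_t\in P$ with $d_X(t,q_t)\le H(t)$. By~\eqref{eq:near} we have $d_X(x,q_t)\le5H_i$. As $P$ is a shortest path, all the $q_t$ lie in a subpath of length at most $10H_i$. We can therefore divide these targets into at most $10H_i/W+1\le13H_i/W$ groups, in each of which the points $q_t$ are within distance $W$ of one another.

Two targets in the same group are at $d_X$-distance at most $5W$. So the union $\mathcal D$ of the sets $D_t$ over a group lies in $B_X(t,KH(t))$ for every $t$ in that group. Hence $e^{-g(t)}\le\mu(D_t)/\mu(\mathcal D)$, and the sum of $e^{-g(t)}$ over the group is at most $1$. Summing over the groups and over the values of $W$ in~\eqref{eq:range}, we see that~\eqref{eq:error} is at most
$$
\sum_W13\left(\frac{H_i}{W}\right)^2\lesssim(1+g_i)^{2/3}\le(1+g_i)\theta_i,
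$$
where the last inequality is (a). This proves (b).

For (c), let $I_k=\{i<m:\ 2^k<H_i\le2^{k+1}\}$ for $k\in\mathbb Z$. Each $I_k$ is an interval. If $i$ and $i+1$ both lie in $I_k$, then $X_{i+1}$ is the petal with target $t_i$, and~\eqref{eq:progress} gives $\theta_i\le6(H_i-H_{i+1})/2^k$. Using (a) for the last element of $I_k$, we get $\sum_{i\in I_k}\theta_i\le9$. For each nonempty $I_k$ let $i(k)\in I_k$ maximize $g_i$. Then
\begin{equation}\label{eq:dyadic}
\sum_{i<m}g_i\theta_i\le9\sum_{k:\,I_k\neq\emptyset}g_{i(k)}.
\end{equation}

Let $Y_i$ be the remaining set at the start of the step that hits $B_i$. Then $g_i=\log(\mu(N_i^+)/\mu(N_i^-))$, where
$$
N_i^+=B_{X_i}(x,KH_i)\qquad\text{and}\qquad N_i^-=B_{Y_i}(x,H_i/K)\supseteq B(x,r).
$$
The last inclusion holds because $B_i\subseteq Y_i$ and $r\le\rho_i\le H_i/K$. Suppose that $i\in I_k$ and $j\in I_{k'}$ with $k'\le k-21$. Then $j>i$, so $X_j\subseteq Y_i$, and $H_j\le2^{-20}H_i\le H_i/K^2$. Consequently $N_j^+\subseteq N_i^-$. The sum of $g_{i(k)}$ over the $k$ in one residue class modulo $21$ therefore telescopes, and it is at most $\log(1/\mu(B(x,r)))$. With~\eqref{eq:dyadic}, this proves (c).
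\end{proof}

\section{Proof of Theorem~\ref{thm:ramsey}}\label{sec:ramsey}

Fix $\delta\in(0,1/K]$, to be chosen at the end. We would like the ball $B(x,\delta^2H_i)$ to be swallowed, rather than split, in each block $X_i$. This may be impossible if a target is much lower than $x$, since the ball can then be wider than the range of $\tau$. Such a target is selected only when $\lambda(x)$ is very large, and in that case we can afford to give up on $x$ with constant probability. We modify the choice of targets accordingly.

When a block $(X,P)$ is created, all the vertices of $X\setminus P$ are declared \emph{active}. A vertex stops being active in this block when it is removed from $Y$ or is deactivated. As long as there are active vertices, let $h$ be their maximal height, let $t$ be an active vertex of maximal score, and proceed as follows.
\begin{enumerate}
\item If $H(t)\ge\delta h$, perform a step with target $t$.
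\item If $H(t)<\delta h$, let $L^+$ be the set of active vertices with height in $(h/2,h]$, and let $L^-$ be the set of those with height in $(h/8,h/2]$. Toss a fair coin. On tails, deactivate $L^+$. On heads, deactivate $L^-$ and then perform steps until $L^+\cap Y=\emptyset$, each time taking as the target a vertex of maximal score in $L^+\cap Y$.
\end{enumerate}
When no active vertex is left, finish the block with arbitrary targets.

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Fix $x\in V$ and $r\ge0$. Let $m$ be the first index with $\delta^2H_m\le r$, and put $B_i=B(x,\delta^2H_i)$ for $i<m$. Say that $x$ \emph{survives} if, in every block $X_i$ with $i<m$, the vertex $x$ stays active until the first step that hits $B_i$, and this step swallows $B_i$. The balls $B_i$ are nested, so $B_i\subseteq X_i$ whenever $x$ has survived the earlier blocks.

Suppose that $x$ survives, and let $y\in V$ and $R=\max\{r,d(x,y)\}$. Let $j\le m$ be the first index with $\delta^2H_j\le R$. Then $B(x,R)\subseteq X_j$, because either $j=0$ or $B(x,R)\subseteq B_{j-1}\subseteq X_j$. By~\eqref{eq:treebound},
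\begin{equation}\label{eq:survive}
d_T(x,y)\le8H_j+13d(x,y)\le\frac{21}{\delta^2}\max\{r,d(x,y)\}.
\end{equation}

To bound the probability of survival, we follow the steps and tosses in $X_0,X_1,\ldots$, up to the first hit in each block. We stop as soon as $x$ fails to survive or reaches $X_m$. A random variable $Z$ starts at $1$ and is updated along the way.

\smallskip
\noindent\emph{Steps.} Consider a step in $X_i$ that hits $B_i$ or is critical. We claim that
\begin{equation}\label{eq:goodstep}
s(t)\ge s(x)\qquad\text{and}\qquad H(t)\ge\delta H_i.
\end{equation}
This is clear for a step of type (1), since $x$ is active. For a step that follows heads in (2), the bound~\eqref{eq:near} gives $H_i\ge H(t)/3>h/8$. As $x$ is still active, it must lie in $L^+$. So $s(t)\ge s(x)$ and $H(t)>h/2\ge H_i/2$, which proves the claim.

At a critical step we therefore have $w=192\delta^2H_i/H(t)\le192\delta\le1/4$. Writing $\P[\text{hit}]=\P[\text{split}]+\P[\text{swallow}]$ in~\eqref{eq:split} and rearranging, we get
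$$
\P[\text{split}]\le\big(e^{\beta w}-1\big)\big(\P[\text{swallow}]+2e^{-\beta}\big).
$$
Put $\phi=2\beta we^{-\beta/2}$. Then $2(e^{\beta w}-1)e^{-\beta}\le\phi\le1/2$, and so
\begin{equation}\label{eq:submart}
\P[\text{miss}]+e^{\beta w}\,\P[\text{swallow}]\ge1-\phi\ge e^{-2\phi}.
\end{equation}
Since $\beta w=768\delta^2\lambda(t)H_i/H(t)$ and $2\phi=4\beta we^{-2\lambda(t)}$, we have $\beta w\1_{\text{hit}}+2\phi\le3072\delta^2\gamma$.

At every step, multiply $Z$ by $0$ if the ball is split and by $\exp(3072\delta^2\gamma)$ otherwise. At a critical step this factor has conditional expectation at least $1$, by~\eqref{eq:submart}. At any other step it equals $1$ almost surely.

\smallskip
\noindent\emph{Tosses.} Say that a toss \emph{concerns} $x$ if $x\in L^+\cup L^-$. At such a toss $x$ is deactivated with probability $1/2$. Multiply $Z$ by $0$ if this happens and by $2$ otherwise. This factor has conditional expectation $1$.

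\smallskip
The number of updates is bounded, so the final value of $Z$ satisfies $\E Z\ge1$. It vanishes unless $x$ survives. Suppose that $x$ survives. By~\eqref{eq:goodstep}, Lemma~\ref{lem:charge} applies with $\rho_i=\delta^2H_i$. Its part (b) shows that the steps in $X_i$ contribute $\lesssim\delta^2g_i\theta_i$ to $\log Z$.

The same bound holds for the tosses. A toss in $X_i$ concerns $x$ only if $H_i\le h<8H_i$, and each execution of (2) reduces the maximal active height by a factor of at least $2$. So at most three tosses in $X_i$ concern $x$. At such a toss, the active vertex $t$ of maximal score has $H(t)<\delta h<8\delta H_i$. Hence
$$
1+g_i\ge\lambda(x)\ge\left(\frac{H_i}{H(t)}\right)^3\ge(8\delta)^{-3}\ge2.
$$
By Lemma~\ref{lem:charge}(a) we then have $g_i\theta_i\ge\frac12(1+g_i)^{2/3}\ge1/(128\delta^2)$. Thus the tosses in $X_i$ contribute at most $3\log2\le384\delta^2g_i\theta_i$ to $\log Z$.

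Lemma~\ref{lem:charge}(c) now yields a universal constant $C_1$ such that $Z\le\mu(B(x,r))^{-C_1\delta^2}$ whenever $x$ survives. Since $\E Z\ge1$, we conclude that
$$
\P[x\text{ survives}]\ge\mu(B(x,r))^{C_1\delta^2}.
$$
Choose $\delta^2=\e/\max\{C_1,K^2\}$. Together with~\eqref{eq:survive}, this gives~\eqref{eq:ramsey}.
\end{proof}

\end{document}
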